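# The 3D-index and the Stokes constants of two-bridge knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every hyperbolic two-bridge knot, we prove the conjecture of Garoufalidis–Gu–Mariño that the 3D-index generates the Stokes constants of the geometric perturbative series to itself. We also prove that this series is Borel–Laplace summable throughout a half-plane, and that its sum is a single state integral. Both statements follow from a theorem on state integrals of arbitrary dimension, which gives their asymptotics along the negative real axis.

## 1. Introduction

The quantum dilogarithm produces three invariants of a hyperbolic knot $K\subset S^3$. The first is a formal series $\Phi_K(\hbar)$ that deforms the complex volume [DG, GSW]. The second is the state integral $Z_K(\tau)$, a holomorphic function on $\mathbb C\setminus\mathbb R_{\le0}$ [Dim, AK]. The third is the 3D-index
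$$\mathrm{Ind}_K(q)=1+\sum_{k\ge1}I_kq^k,$$
an integral $q$-series that counts normal surfaces [DGG, GHHR]. We mean the rotated index at charges $(0,0)$. This paper shows that, for two-bridge knots, the first invariant determines the other two.

Garoufalidis conjectured that $\Phi_K$ is resurgent [Gar]. Garoufalidis–Gu–Mariño found numerically that its Borel transform has a tower of singularities at which the series reappears, and conjectured that the multiplicities are given by the 3D-index [GGM1, GGM2]. The lack of an explanation for this relation is noted in [GW]. Fantini–Wheeler proved summability for one-dimensional state integrals, which covers $4_1$ and $5_2$, and computed the Stokes matrix of $4_1$ [FW].

Put $\hbar=-2\pi i/\tau$. Remove from $\Phi_K$ its exponential factor and a power of $\tau$, so that it becomes $\sum_{k\ge0}f_k\tau^{-k-1}$, and let $b(\zeta)=\sum f_k\zeta^k/k!$ be its Borel transform.

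**Theorem 1.1.** *Let $K$ be a hyperbolic two-bridge knot.*

*(a) The germ $b$ extends holomorphically to $\operatorname{Re}\zeta>0$. Its Laplace transform in every direction of this half-plane is the state integral, with the same factors removed.*

*(b) For some $\varepsilon>0$, it extends further to $\operatorname{Re}\zeta>-\varepsilon$ cut along the rays $2\pi ik+\mathbb R_{\le0}$, $k\in\mathbb Z\setminus\{0\}$. Near $2\pi ik$,*
$$b(\zeta)=\operatorname{sgn}(k)\,\frac{I_{|k|}}{2\pi i}\,b(\zeta-2\pi ik)\log(\zeta-2\pi ik)+\text{holomorphic}.$$

Part (b) says that the geometric diagonal entry of the Stokes matrix is $\mathrm{Ind}_K(q)$. We know of no earlier proof for an infinite family of knots. We do not compute the other entries of this matrix, and the conjecture for general hyperbolic knots is not settled here.

### 1.1. Deforming the volume

Write $\mathbf e(x)=e^{2\pi ix}$. A *datum* $\Xi=(A,d,\nu)$ consists of a symmetric integer $n\times n$ matrix $A$, a vector $d\in\mathbb Z_{>0}^n$, and a vector $\nu$ with $2\nu_j\in A_{jj}+2\mathbb Z$. On the strip $-1<\operatorname{Re}x_j<0$ put
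$$V(x)=\sum_jd_j\Lambda(x_j)+\tfrac12x^TAx+\nu\cdot x,\qquad \Lambda(x)=\frac{\mathrm{Li}_2(\mathbf e(x))}{(2\pi i)^2}.$$
With $u_j=\mathbf e(x_j)$ and $D$ the Bloch–Wigner function, define
$$E_j(u)=\mathbf e(\partial_jV)=\frac{(-1)^{A_{jj}}\prod_iu_i^{A_{ij}}}{(1-u_j)^{d_j}},\qquad \mathrm{vol}(u)=-\sum_jd_jD(u_j).$$

We call a critical point $x^*$ of $V$ *dominant* if it has two properties:

1. The vector $a=\operatorname{Re}x^*$ lies in $(-\frac12,0)^n$.
2. Every sequence in $(\mathbb C\setminus\{0,1\})^n$ with all $E_j\to1$ and $\liminf\mathrm{vol}\ge\mathrm{vol}(u^*)$ converges to $u^*=\mathbf e(x^*)$.

Since $\operatorname{Im}\Lambda''=\operatorname{Im}u/|1-u|^2$, the first property makes $\operatorname{Im}V''(x^*)$ negative definite. Let
$$\Psi(x)=\exp\Big(-\sum_{k\ge0}\frac{B_k}{k!}\mathrm{Li}_{2-k}(\mathbf e(x))\hbar^{k-1}\Big),\qquad Q(x)=\tfrac\tau2x^TAx+(\tau+1)\nu\cdot x.$$
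Formal Gaussian integration of $\prod\Psi(x_j)^{d_j}\mathbf e(Q(x))$ at $x^*$ gives
$$\Phi_\Xi=\mathbf e(\tau V(x^*))\,\tau^{1-n/2}\sum_{k\ge0}f_k\tau^{-k-1}.$$
The case $n=1$ is of the type studied in [FW].

### 1.2. State integrals and the index

Let $q=\mathbf e(\tau)$ and $\tilde q=\mathbf e(-1/\tau)$. Faddeev's quantum dilogarithm is given for $\operatorname{Im}\tau>0$ by $\Phi(z;\tau)=(q\mathbf e(z);q)_\infty/(\mathbf e(z/\tau);\tilde q)_\infty$. Define
$$F(x)=\prod_j\Phi(\tau x_j;\tau)^{d_j}\,\mathbf e(Q(x)),\qquad Z_\Xi(\tau)=\int_{\mathcal J_\tau}F(x)\,dx,$$
where $\mathcal J_\tau$ is the plane $x=(1+1/\tau)a+iy/\sqrt\tau$, $y\in\mathbb R^n$. Its orientation fixes the sign of $\Phi_\Xi$. We write
$$Z_\Xi(\tau)=\mathbf e(\tau V(x^*))\,\tau^{1-n/2}f(\tau).$$

The tetrahedron index is defined by the expansion, for small $\xi$,
$$\sum_eI_\Delta(m,e)\xi^e=\frac{(q^{1-m/2}/\xi;q)_\infty}{(q^{-m/2}\xi;q)_\infty}.$$
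The index of the datum is
$$\mathrm{Ind}_\Xi(q)=\sum_{k\in\mathbb Z^n}(-q^{1/2})^{2\nu\cdot k}\sum_e\prod_{j=1}^n\prod_{l=1}^{d_j}I_\Delta(-k_j,e_{j,l}),\tag{1}$$
where $e$ runs over the integer arrays with $\sum_le_{j,l}=(Ak)_j$.

**Theorem 1.2.** *If $\Xi$ has a dominant critical point, then (a) and (b) hold for $\Phi_\Xi$, $Z_\Xi$ and $\mathrm{Ind}_\Xi$.*

### 1.3. Proving the conjecture

Along the positive axis the state integral decays exponentially. Along the negative axis it grows, and the index appears as the coefficient.

**Theorem 1.3.** *Suppose that $\Xi$ has a dominant critical point. For every small $\varepsilon>0$ there is $\varepsilon'>0$ such that, as $\operatorname{Re}\tau\to-\infty$ on the lines $\operatorname{Im}\tau=\pm1$,*
$$f(\tau)=\mathrm{Ind}_\Xi(q^{\pm1})\int_0^{-\varepsilon}e^{-\tau\zeta}b(\zeta)\,d\zeta+O(e^{-\varepsilon'|\tau|}).$$

Theorem 1.2 follows from this by the Phragmén–Lindelöf principle. The mechanism of Theorem 1.3 is as follows. Near the negative axis, $\mathcal J_\tau$ winds infinitely often around the torus $\mathbb R^n/\mathbb Z^n$. The coefficient of the geometric thimble is the intersection number with the plane $\operatorname{Re}x=a$, and the $k$-th winding contributes the $k$-th term of (1).

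Several ideas come from earlier work.

- Patching local integrands across the cuts of the dilogarithm is the idea of [FW] in dimension one.
- The tetrahedron index appears as a ratio of quantum dilogarithms in [DGG, GK].
- Convexity along the plane $\operatorname{Re}x=a$ underlies the proofs of the Andersen–Kashaev volume conjecture in [BGP, BW].
- Lemma 2.2 is an explicit form of the microlocal Morse lemma [KS], with Malgrange's condition at infinity as in [Ph].
- The escape argument in Section 4.2 resembles Bowditch's for Markoff triples [Bow].

Section 2 constructs a filtered homology and computes its top part. Section 3 proves Theorems 1.3 and 1.2. Section 4 treats two-bridge knots. The appendix collects estimates for Faddeev's function. Throughout, $C$ and $\kappa$ denote large and small positive constants independent of $\tau$.

## 2. A filtered homology for state integrals

In this section $x^*$ is dominant and $\tau=-N+i$ with $N\to+\infty$. Thus $q$ runs around the circle $|q|=e^{-2\pi}$. We write $x=\theta+is$ and $z_j=\mathbf e(\tau x_j)$, so that $|z_j|=|q|^{\theta_j}e^{2\pi Ns_j}$.

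### 2.1. Chains and levels

The function with asymptotics $\Psi$ in this regime is
$$\phi(x)=\frac{(1/z;q)_\infty}{(u;\tilde q)_\infty}.$$
It is holomorphic for $\theta>-1$ and satisfies
$$\phi(x+1)=(1-q^{-1}/z)\,\phi(x),\qquad \phi(x-1/\tau)=(1-u)\,\phi(x).\tag{2}$$
Its growth is governed by the continuous function $H$ on $\mathbb C$ that equals $\operatorname{Im}\Lambda$ on the strip and satisfies $\partial_\theta H=\frac1{2\pi}\log|1-u|$. By Jensen's formula, $H(x+1)=H(x)+\max(0,-s)$. Put $G(x)=\prod\phi(x_j)^{d_j}\mathbf e(Q(x))$.

Let $\Bbbk$ be the ring of continuous functions of $q$ on the circle, and let
$$\mathcal R=\Bbbk\big[z_j^{\pm1},\,(1-q^k/z_j)^{-1}:k\in\mathbb Z,\ 1\le j\le n\big].$$
Write $\phi(x-k)=p_k(z)\phi(x)$. Define a subsheaf $\mathcal L$ of the constant sheaf $\mathcal R$ on $\mathbb C^n$ by the following condition. An element $r$ lies in $\mathcal L_x$ if $r/p_k(z_j)^{d_j}$ is a Laurent polynomial in $z_j$ whenever $x_j$ lies in the real interval $(k-1,k]$. Since $p_k=(1-q^k/z)p_{k+1}$, the stalks increase as a real coordinate moves to the right.

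Expand $r$ at $z_j=\infty$ if $s_j\ge0$, and at $z_j=0$ otherwise. Let $v_s(r)$ be the maximum of $\mu\cdot s$ over the monomials $z^\mu$ that occur. It is continuous in $s$. The *level* of $r$ is
$$h_r(x)=\sum_jd_jH(x_j)+\operatorname{Im}\big(\tfrac12x^TAx+\nu\cdot x\big)+v_s(r).$$
The sections of level less than $\eta$ form a subsheaf $\mathcal L^{<\eta}$. We abbreviate $h_{z^\mu}$ to $h_\mu$. On the strip, $h_\mu=\operatorname{Im}V_\mu$ with $V_\mu=V+\mu\cdot x$, and the definition of $D$ gives
$$h_\mu=\frac{\mathrm{vol}(u)}{4\pi^2}+s\cdot\operatorname{Re}\nabla V_\mu.\tag{3}$$

By (2), an integer translation of $x$ takes a function $Gr$ to another function of this form and preserves stalks and levels. Hence $\mathcal L$ and its filtration descend to $X=\mathbb C^n/\mathbb Z^n$.

For a subsheaf $\mathcal G$, let $C_\bullet(\mathcal G)$ be the complex of compactly supported currents on $X$ with coefficients in $\mathcal G$. Its elements are finite sums $T\otimes r$, with $r$ a section near the support of $T$. For large $N$ put $I_\tau(T\otimes r)=\int_TGr\,dx$.

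**Lemma 2.1.** *The functional $I_\tau$ vanishes on boundaries. It is $O(e^{2\pi N\eta})$ on each element of $C_n(\mathcal L^{<\eta})$.*

*Proof.* Suppose $r\in\mathcal L_x^{<\eta}$, and translate so that $-1<\theta_j\le0$. The denominator of $r$ involves only the non-real coordinates, for which $|z_j|$ is exponentially large or small. By Lemma A.1(2), $Gr$ is therefore holomorphic and $O(e^{2\pi N\eta})$ on a fixed neighbourhood of $x$. Now use Stokes' theorem and Cauchy's estimates. ∎

### 2.2. Descent

**Lemma 2.2.** *Suppose there is $\kappa\in(0,1)$ such that*
$$(1+|s|)\,|\nabla h_\mu(x)|\ge\kappa\quad\text{whenever}\quad h_\mu(x)\ge\eta_0,\ \ -1<\theta_j\le0,\ \ x_j\ne0.\tag{4}$$
*Then $C_\bullet(\mathcal L)/C_\bullet(\mathcal L^{<\eta_0})$ is acyclic. The same is true if $h_0$ is first changed by a smooth function with compact support in the open strip.*

*Proof.* We begin with a local statement. Each point $p$ has a ball, of radius at most $1$, on which $\mathcal L$ is a finite direct sum of subsheaves. The level of a section is the maximum of the levels of its components. Each summand either has level below $\eta_0$ on the ball, or has a unit vector along which its stalks increase and its levels fall at rate at least $\kappa/(2+2|\operatorname{Im}p|)$.

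To prove this, take $-1<\operatorname{Re}p_j\le0$. If some $p_j=0$, use one summand and translate $x_j$ to the right. The stalks increase, and $\partial_{\theta_j}h_r\le-1$ near $p$ for every $r$, because $\log|1-u_j|\to-\infty$.

Otherwise fix a large $M$. In each variable, split the expansion of $r$ into the single powers $z_j^{\mu_j}$ with $|\mu_j|\le M$, the part with exponents above $M$, and the part with exponents below $-M$. The two expansions agree on Laurent polynomials, so this is a splitting of sheaves.

The part with exponents above $M$ is polynomial in $z_j$ when $s_j\ge0$. Its stalks therefore increase as $s_j$ decreases, and its levels fall at rate at least $1$ if $M$ is large. For the part with exponents below $-M$ we increase $s_j$ instead. The remaining summands are finitely many monomials. For each, either $h_\mu(p)<\eta_0$, or by (4) we may use the direction of $-\nabla h_\mu(p)$ on a small enough ball.

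Now let $\omega$ be a chain of level less than $\eta$, supported in $|s|\le R_0$, whose boundary has level less than $\eta_0$. Let $R_1$ be a constant to be specified, and cover $|s|\le R_1+1$ by finitely many such balls. Choose a cubical grid on $X$, of mesh $\ell$, so fine that the $\ell$-neighbourhood of each cube in this region lies in one ball. Colour the cubes with $4^n$ colours so that cubes of one colour are at least $\ell$ apart. For each colour, let $\chi$ be a smooth function that equals $1$ within $\ell/8$ of its cubes and vanishes beyond $\ell/4$.

Fix a small $\delta$. Near each cube, let $\mathsf T$ translate each summand along its vector by the distance $\delta(2+2|\operatorname{Im}p|)/\kappa$, leaving alone the summands of level below $\eta_0$. Let $\mathsf S$ be the prism operator, so that $\partial\mathsf S+\mathsf S\partial=1-\mathsf T$. Put
$$P=1-\partial\,\mathsf S\chi-\mathsf S\chi\,\partial.$$
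Neither $P$ nor $\mathsf S\chi$ raises levels, so $P\omega$ is homologous to $\omega$ in the quotient complex. Within $\ell/16$ of the cubes of this colour, $P$ equals $\mathsf T$.

Apply these operators for all colours in turn, with $\delta$ so small that the total displacement is below $\ell/16$. The result has level less than $\max(\eta-\delta,\eta_0)$ everywhere. One such round enlarges a support bound $R$ by at most $C\delta(1+R)$, where $C$ depends only on $n$ and $\kappa$. After $\lceil(\eta-\eta_0)/\delta\rceil$ rounds, the support thus lies within a bound independent of the grid and of $\delta\le1$. Take this bound as $R_1$. The final chain has level less than $\eta_0$. ∎

### 2.3. The geometric thimble

Put $h^*=\operatorname{Im}V(x^*)$. At $x^*$ the function $h_0$ is strictly concave in real directions. Let $\Theta$ be a small real ball centred at $x^*$, with its standard orientation and coefficient $1$.

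On the plane $\theta=a$, the function $h_0$ is strictly convex with minimum $h^*$. Given $\eta_0<h^*$, we can therefore choose a smooth probability density $\chi(\theta)$ supported so near $a$ that $h_0>\eta_0$ on $\operatorname{supp}\chi+i\mathbb R^n$. For an $n$-chain $T$, let $\langle T\rangle\in\Bbbk$ be the value on $\chi(\theta)\,d\theta$ of the coefficient of $z^0$ in $T$. This functional vanishes on boundaries and on $C_n(\mathcal L^{<\eta_0})$, and $\langle\Theta\rangle=1$.

**Proposition 2.3.** *Let $\eta_0<h^*$ be close enough to $h^*$. Every $T\in C_n(\mathcal L)$ whose boundary has level less than $\eta_0$ satisfies*
$$I_\tau(T)=\langle T\rangle\,I_\tau(\Theta)+O(e^{2\pi N\eta_0}).$$

*Proof.* Let $B$ be a small ball around $x^*$. If $\eta_0$ is close to $h^*$, then (4) holds except for $x\in B$ and $\mu=0$. Otherwise there would be a sequence of other pairs $(x,\mu)$ with $\liminf h_\mu\ge h^*$ and $(1+|s|)\nabla V_\mu\to0$. By (3) and dominance, $u\to u^*$ along it. Then $x\to x^*$ and eventually $\mu=0$, a contradiction.

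The function $h_0$ has a Morse point of index $n$ at $x^*$. As in the proof of [Mil, Theorem 3.2], lower it inside $B$ to a function $h_0'$ with the same critical points and with $h_0'(x^*)<\eta_0$. Lemma 2.2 applies to the modified levels. So the homology of $C_\bullet(\mathcal L)/C_\bullet(\mathcal L^{<\eta_0})$ is that of the pair $(\{h_0'<\eta_0\},\{h_0<\eta_0\})$ with coefficients in $\Bbbk$. In degree $n$ this is free of rank one.

For $\eta_0$ close to $h^*$, the ball $\Theta$ is a relative cycle. It is a generator because $\langle\Theta\rangle=1$. Hence $T$ is homologous to $\langle T\rangle\Theta$, and Lemma 2.1 applies. ∎

## 3. Asymptotics of state integrals

For $k\in\mathbb R^n$, let $D_k$ be the diagonal matrix with entries $d_j$ where $k_j<0$ and $0$ elsewhere. Put
$$A_k=A-D_k,\qquad \nu_k=\nu-\tfrac12D_k\mathbf 1,\qquad \lambda_k=A_ka+\nu_k.$$
The real part of $\partial_jV(x^*)=0$ reads $(Aa+\nu)_j=d_j\arg(1-u_j^*)/2\pi$. This number lies strictly between $0$ and $d_j(\frac12+a_j)$. Therefore
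$$\lambda_k\cdot k\ge\kappa|k|.\tag{5}$$
On $\mathcal J_\tau$ the term quadratic in $y$ is real, so for $|\tau|\ge1$
$$\big|\mathbf e\big(\tfrac\tau2x^TA_kx+(\tau+1)\nu_k\cdot x\big)\big|=\exp\Big(O(1+|\operatorname{Im}\tau|)-2\pi\operatorname{Re}\big(\sqrt\tau+\tfrac1{\sqrt\tau}\big)\,\lambda_k\cdot y\Big).\tag{6}$$

### 3.1. The positive axis

Combining (5) and (6), for $k=y$, with Lemma A.1(3) shows that $Z_\Xi$ converges, is holomorphic, and satisfies
$$|f(\tau)|\le\exp\big(C|\tau|/\cos^4(\tfrac12\arg\tau)\big)\qquad(|\tau|\ge1).\tag{7}$$

We use analytic stationary phase [Sj, §2]. Suppose that a holomorphic amplitude has a uniform Gevrey-1 expansion, and that the real part of a holomorphic phase has a nondegenerate maximum, at a critical point, on a small $n$-disc. Then the integral over the disc has the Gevrey-1 expansion given by formal Gaussian integration. In particular $b$ converges near $0$. By optimal truncation, the normalised integral differs from a truncated Laplace transform of $b$ by an exponentially small term.

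For $\tau\to+\infty$, move the contour to $a+i\mathbb R^n$. There $\operatorname{Im}V$ is strictly convex, with its minimum at $x^*$, and grows at least linearly. By Lemma A.1(1), the part of the integral away from $x^*$ is relatively exponentially small. Hence
$$f(\tau)=\int_0^\varepsilon e^{-\tau\zeta}b(\zeta)\,d\zeta+O(e^{-\varepsilon'\tau})\qquad(\tau\to+\infty).\tag{8}$$

### 3.2. Expanding the integrand

Let $\operatorname{Im}\tau>0$ and $k\in\mathbb Z^n$. Write $x=k+x'$ and $w_j=q^{k_j/2}\mathbf e(\tau x_j')$. The product formulas give
$$\Phi(\tau x_j;\tau)=\phi(x_j')\,\frac{(q^{1+k_j/2}w_j;q)_\infty}{(q^{k_j/2}/w_j;q)_\infty}=\phi(x_j')\sum_eI_\Delta(-k_j,e)\,w_j^{-e},\tag{9}$$
the series being the expansion for large $w_j$. Also $\mathbf e(Q(x))=\mathbf e(Q(x'))(-q^{1/2})^{2\nu\cdot k}w^{Ak}$.

For $k_j<0$, the ratio in (9) is $(-q^{1/2}w_j)^{|k_j|}$ times the same ratio with $|k_j|$ in place of $k_j$. Hence
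$$F(x)=G(x')\,(-q^{1/2})^{2\nu_k\cdot k}\,w^{A_kk}R_k(w),\qquad R_k=\prod_j\Big(\frac{(q^{1+|k_j|/2}w_j;q)_\infty}{(q^{|k_j|/2}/w_j;q)_\infty}\Big)^{d_j}.$$
Expanding $R_k$ in $|w_j|>1$ gives $F(x)=\sum_\mu c_{k,\mu}\,G(x')\,\mathbf e(\tau\mu\cdot x')$, where
$$c_{k,\mu}=(-q^{1/2})^{2\nu_k\cdot k}\,q^{k\cdot\mu/2}\,[w^{\mu-A_kk}]R_k\in\mathbb Z((q)).\tag{10}$$
By (9), $c_{k,0}$ is the $k$-th term of (1).

Cauchy's estimate on $|w_j|=|q|^{t_j}$ gives
$$|c_{k,\mu}|\le C\,|q|^{\,k\cdot(\mu/2+\nu_k+A_kt)-t\cdot\mu},\tag{11}$$
uniformly for $t$ in compact subsets of $(-1,0)^n$ and $|q|$ bounded away from $1$. Taking $t=a$ and using (5), we get $|c_{k,0}|\le C|q|^{\kappa|k|}$. So $\mathrm{Ind}_\Xi=\sum_kc_{k,0}$ converges for $|q|<1$ and lies in $1+q\mathbb Z[[q]]$.

Return to $\tau=-N+i$. Fix $0<\varrho<\min|a_j|$ and cut $\mathbb R^n$ into the cubes $k+[\varrho-1,\varrho]^n$. The plane $\mathcal J_\tau$ is the graph $s=s_*(\theta)$ of an affine function, with $s_{*,j}$ close to $(\theta_j-a_j)/2N$.

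Over the cube $k$, with $\theta'=\theta-k$, we have $|w_j|=|q|^{t_j}$ on $\mathcal J_\tau$, where
$$t_j=\tfrac12(\theta_j'+a_j)+O(N^{-1}+|k_j|N^{-2}).$$
Both $|q^{1+|k_j|/2}w_j|$ and $|q^{|k_j|/2}/w_j|$ are then bounded away from $1$. So the term in $w^e$ of $R_k$ is $O(|q|^{\kappa|e|})$. Together with (5) and (6), this gives on $\mathcal J_\tau$
$$\big|c_{k,\mu}\,\mathbf e\big(\tfrac\tau2x'^TA_kx'+(\tau+1)\nu_k\cdot x'+\tau\mu\cdot x'\big)\big|\le C|q|^{\kappa(|k|+|\mu-A_kk|)}.\tag{12}$$
By Lemma A.1(2), the term $c_{k,\mu}G(x')\mathbf e(\tau\mu\cdot x')$ obeys the same bound with an extra factor $e^{CN}$.

### 3.3. From the contour to a finite chain

For $\mu\ne0$ the sum $\sum_kc_{k,\mu}$ may diverge, so we cannot push all of $\mathcal J_\tau$ onto the real torus. We move the offending terms instead to places where their level is very low.

**Proposition 3.1.** *For every $\eta_0$ there is $T\in C_n(\mathcal L)$, with boundary of level less than $\eta_0$, such that*
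$$Z_\Xi(\tau)=I_\tau(T)+O(e^{2\pi N\eta_0}),\qquad \langle T\rangle=\mathrm{Ind}_\Xi(q).$$

*Proof.* We choose large constants $M$, $C_1$, $C_2$, $L$, in this order.

*Monomials.* Each cell $\sigma$ of the cubical decomposition lies in a unique half-open cube $k+[\varrho-1,\varrho)^n$. A *monomial* is a pair $m=(\sigma,\mu)$. Its function is
$$G_m(x)=G(x-k)\,\mathbf e(\tau\mu\cdot(x-k)),$$
which is holomorphic near $\bar\sigma+i\mathbb R^n$. Its level is $h_m(x)=h_\mu(x-k)$.

On a face $\sigma'$ of $\sigma$, the relation (2) writes $G_m$ as a finite combination of functions of monomials $(\sigma',\mu')$ with $|\mu'-\mu|\le C$. This defines a boundary operator $\partial$. The monomials obtained from $m$ by iterating it, together with $m$, are its *descendants*. Their levels are at most $h_m$.

Call $m$ *top* if its cell has dimension $n$, and then write $c_m=c_{k,\mu}$. The sum $c=\sum c_mm$ over top monomials is a cycle, since its terms are Laurent expansions of the single function $F$.

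Up to a uniformly bounded error, $h_m(\theta+is)$ equals
$$\ell_m(\theta,s)=(\mu+A_s\theta'+\nu_s)\cdot s,$$
which is linear in $s$ on each orthant. Descendants $m'$ satisfy $\ell_{m'}\le\ell_m$. Taking $t=\frac12(\theta'+a)$ in (11), we find for top $m$ and every $\theta$ in its cube that
$$|c_m|\le C|q|^{\frac12\ell_m(\theta,k)+\frac\kappa2|k|-C|\mu|}.\tag{13}$$

Call a top monomial *tame* if $|c_m|\le C_1|q|^{\kappa|k|/4}$ on the whole circle. For large $C_1$, all top monomials with $\mu=0$ are tame. By (13), a non-tame one with $|\mu|\le M+C$ has $k\ne0$ and $\ell_m(\theta,k/|k|)\le-\kappa/2$ on its whole cube.

*Heights.* Give every monomial $m=(\sigma,\mu)$ a height $s_m\in\mathbb R^n$ as follows.

1. If $|\mu|>M$, put $s_m=-L\mu/|\mu|$.
2. If $|\mu|\le M$ and $m$ descends from a non-tame top monomial $\tilde m$, with cube $\tilde k$, put $s_m=L\xi$. Here $\xi$ is a unit vector from a fixed finite set, has the same signs as $\tilde k$, and is so close to $\tilde k/|\tilde k|$ that $\ell_{\tilde m}(\theta,\xi)\le-\kappa/4$.
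3. Otherwise put $s_m=0$, and call $m$ a *core* monomial.

Let $m'$ be a monomial, and let each of $v_0,\dots,v_p$ be either a monomial from which $m'$ descends or the symbol $*$. The *piece* $m'[v_0,\dots,v_p]$ is the chain
$$\Big\{\theta+i\sum_lt_ls_{v_l}:\ \theta\in\overline{\sigma(m')},\ t\in\Delta^p\Big\}$$
with coefficient $G_{m'}$. The pieces span a complex.

Let $K_v$ be the cone operator that prefixes the vertex $v$. Define inductively $\mathsf r(m)=m[m]+K_m\mathsf r(\partial m)$. The cone formula gives
$$\partial\,\mathsf r=\mathsf r\,\partial,\qquad \mathsf r(m)-m[*]=\partial K_*\mathsf r(m)+K_*\mathsf r(\partial m).\tag{14}$$

*Estimates.* Let $m$ be top, with $|k|_\infty\le K:=\lfloor C_2N\rfloor$. Take $L$ large enough that $|s_*|\le L$ over these cubes. On a piece $m'[v_0,\dots,v_p]$ of $c_m\mathsf r(m)$ or $c_mK_*\mathsf r(\partial m)$, Lemma A.1(2) bounds the integrand, for large $N$, by
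$$e^{CN}\,|c_m|\,|q|^{\mu\cdot\theta'}\,e^{2\pi N\ell_{m'}(\theta,s)}.\tag{15}$$
Here $C$ is independent of $C_2$, $L$ and $\mu$.

The cubes adjacent to one cell have weakly the same signs. Hence the heights of types 2 and 3 in a piece, and $s_*$ up to $O(1/N)$, lie in one closed orthant. The function $\ell_{m'}$ is linear there. Elsewhere it differs from that linear function by at most a constant times the distance to the orthant. By convexity, it is enough to bound (15) at the vertices, provided that we add $CL$ to $\ell_{m'}$ at vertices of type 1. The vertices behave as follows.

- At a vertex of type 1 or 2, this corrected value is at most $-\kappa_1L(1+|\mu|)$, where $\kappa_1>0$ is independent of $C_2$ and $L$. For type 1 this needs $M$ large. By (11), $|c_m||q|^{\mu\cdot\theta'}\le e^{C_3N(1+|\mu|)}$ with $C_3$ independent of $L$. So (15) is at most $e^{-\kappa_1LN(1+|\mu|)}$ for large $L$.
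- At a core vertex, $m$ is tame and $|\mu|\le M+C$. So (15) is at most $e^{CN}|q|^{\kappa|k|/4}$.
- At $*$, it is at most $e^{CN}|q|^{\kappa(|k|+|\mu-A_kk|)}$, by (12).

*Conclusion.* Call a quantity negligible if it is $O(e^{2\pi N\eta_0})$. Let $c^K$ be the part of $c$ with $|k|_\infty\le K$. For large $C_2$, the integral of $F$ over the rest of $\mathcal J_\tau$ is negligible, by (12).

The boundary $\partial c^K$ comes from cubes with $|k|_\infty=K$, so by the three estimates the integral over $K_*\mathsf r(\partial c^K)$ is negligible. By (14) and Stokes' theorem, $Z_\Xi$ is therefore the integral over $\mathsf r(c^K)$, up to a negligible error. For large $L$, the pieces of $\mathsf r(c^K)$ with no core vertex are negligible in total.

Let $T$ be the image in $X$ of all pieces of $\mathsf r(c)$ that have a core vertex, with no restriction on $k$. These pieces have bounded $\mu$, and their heights lie in a finite set. So they project to finitely many chains. Their coefficients are $O(|q|^{\kappa|k|/4})$ and sum to elements of $\Bbbk$. Thus $T\in C_n(\mathcal L)$. The terms with $|k|_\infty>K$ have level at most $C$, so they contribute negligibly to $I_\tau(T)$.

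The pieces with no core vertex span a subcomplex, and $\mathsf r(c)$ is a cycle. Hence $\partial T$ consists of such pieces, whose level is below $\eta_0$ for large $L$.

Finally, only the pieces $m[m]$ with $m$ top meet the planes near $\theta\equiv a$. Those with $\mu=0$ are all core. Hence $\langle T\rangle=\sum_kc_{k,0}$. ∎

### 3.4. Proofs of the theorems

*Proof of Theorem 1.3.* On the upper line, Propositions 2.3 and 3.1 give
$$Z_\Xi(\tau)=\mathrm{Ind}_\Xi(q)\int_\Theta G\,dx+O(e^{2\pi N\eta_0}),\qquad \eta_0<h^*.$$
By Lemma A.1(1) and analytic stationary phase, $\int_\Theta G\,dx$ has the Gevrey-1 expansion $\Phi_\Xi$. The branch of $\tau^{-n/2}$ is the principal one, because the oriented plane $(i/\sqrt\tau)\mathbb R^n$ turns into $\mathbb R^n$ as $\arg\tau$ goes from $0$ to $\pi$. This proves the claim for $\operatorname{Im}\tau=1$.

For the lower line, consider the datum $\Xi'=(\operatorname{diag}(d)-A,\ d,\ d/2-\nu)$. It satisfies $E_j'(1/\bar u)=\overline{E_j(u)}$, and $\overline{x^*}$ is a dominant critical point for it. By Lemma A.1(4),
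$$\overline{Z_\Xi(\bar\tau)}=(-1)^n\,\mathbf e\Big(\tfrac{\tau+3+1/\tau}{12}\sum_jd_j\Big)Z_{\Xi'}(\tau).$$
By (8), the formal series are related in the same way. Formula (10) shows that $c_{-k,0}$ for $\Xi'$ equals $c_{k,0}$ for $\Xi$, so the two indices agree. The claim for $\operatorname{Im}\tau=-1$ is thus the conjugate of the claim already proved for $\Xi'$. ∎

*Proof of Theorem 1.2.* Let $\Omega$ be the set of points at distance at least $1$ from $\mathbb R_{\le0}$. By Theorem 1.3, $\tau f$ is bounded on $\partial\Omega$. We show that it is bounded on $\Omega$, using the Phragmén–Lindelöf principle three times.

First, (7) shows that $f$ has exponential type on every closed sector avoiding the negative axis, and order at most $5$ in $\Omega$. Apply the principle to $e^{C\tau}f$ in sectors of opening less than $\pi/5$ along the two boundary lines. It follows that $f$ has exponential type in all of $\Omega$.

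Next, the remainder in (8) has exponential type in the right half-plane and decays exponentially on the axis. It therefore decays in a thin sector around the axis. So $\tau f$ is bounded in that sector.

The two remaining parts of $\Omega$ have opening less than $\pi$, and $\tau f$ is bounded on their boundaries. Hence $f=O(1/\tau)$ on $\Omega$.

Now put
$$\tilde b(\zeta)=\frac1{2\pi i}\int_{\partial\Omega}f(\tau)e^{\tau\zeta}\,d\tau,$$
with $\partial\Omega$ traversed from $-i-\infty$ to $i-\infty$. This function is holomorphic for $\operatorname{Re}\zeta>0$ and has exponential growth in closed subsectors. By Cauchy's formula its Laplace transform is $f$.

Insert Theorem 1.3. The error terms and the bounded part of $\partial\Omega$ contribute functions holomorphic for $\operatorname{Re}\zeta>-\varepsilon'$. With $I_0=1$ and $\zeta_k=\zeta+2\pi ik$, the main terms contribute
$$\frac1{2\pi i}\sum_{k\ge0}I_k\int_{-\varepsilon}^0b(\xi)\left(\frac{e^{i(\zeta_k-\xi)}}{\zeta_k-\xi}-\frac{e^{-i(\zeta_{-k}-\xi)}}{\zeta_{-k}-\xi}\right)d\xi.$$
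The series converges locally uniformly off the cuts, since $\sum|I_k|e^{-2\pi k}<\infty$. The term $k=0$ is entire. The other terms are Cauchy integrals with exactly the logarithmic singularities stated in (b).

In particular $\tilde b$ is holomorphic at $0$. Watson's lemma and (8) then give $\tilde b=b$. ∎

## 4. Two-bridge knots

### 4.1. The canonical triangulation

A non-constant word $\epsilon\in\{\pm1\}^{n+1}$ describes a path of left and right turns through $n+1$ Farey triangles. It determines a hyperbolic two-bridge link $K_\epsilon$, and every such link arises in this way. We recall the Sakuma–Weeks triangulation of its complement [SW; GF, Appendix].

It has $n$ layers of two tetrahedra, lying between triangulated four-punctured spheres $S_1,\dots,S_{n+1}$. Each $S_j$ has two edges of each of three slopes. We call a slope *new* or *old* if it is opposite the side by which the path enters or leaves the $j$-th triangle, respectively. The third slope is the *pivot*.

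Layer $j$ replaces the old edges of $S_j$ by the new edges of $S_{j+1}$. Each of the other four edges meets each of its two tetrahedra once. If $\epsilon_j=\epsilon_{j+1}$, the pivot persists and the new slope becomes old. Otherwise the new slope becomes the pivot and the pivot becomes old. The sphere $S_1$ is folded along its new edges, which identifies its other four edges. Likewise $S_{n+1}$ is folded along its old edges.

Let $\alpha_{j,l},\alpha'_{j,l},\alpha''_{j,l}$ be the angles of the two tetrahedra $l=1,2$ of layer $j$. The angle $\alpha$ sits at the exchanged edges. The angle $\alpha'$ sits at the new edges of $S_j$ if $\epsilon_j=1$, and at its pivot edges otherwise.

Define $\Xi_\epsilon$ by $d_j=2$ and the tridiagonal matrix $A$ with
$$A_{jj}=1-\tfrac12(\epsilon_j+\epsilon_{j+1}),\qquad A_{j-1,j}=\epsilon_j,\qquad \nu_j=1-\tfrac12A_{jj}.$$
Consider the system
$$\alpha_{j,1}=\alpha_{j,2}=:\alpha_j,\qquad \alpha'_{j,1}+\alpha'_{j,2}+(A\alpha)_j=2\pi\nu_j.\tag{16}$$

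This system implies the edge equations. To see it, put $\alpha_0=\alpha_{n+1}=0$, and label the new, old and pivot edges of $S_j$ by
$$\alpha_{j-1},\qquad 2\pi-\alpha_j,\qquad \pi+\alpha_j-\alpha_{j-1}.$$
By (16), crossing a layer adds its dihedral angles to these labels, and an old edge closes up at $2\pi$. In $S_1$, the old and pivot labels have sum $3\pi$, so the four identified edges receive the total angle $2(4\pi-3\pi)$. In $S_{n+1}$, the new and pivot labels have sum $\pi$, and the four identified edges again receive $2\pi$. The three labels at a puncture always add up to $3\pi$, which is the meridian equation.

The same computation works multiplicatively. Put $u_0=u_{n+1}=1$. The equations $E_j=1$ read
$$u_{j-1}^{\epsilon_j}\,u_{j+1}^{\epsilon_{j+1}}=(1-u_j^{\epsilon_j})(1-u_j^{\epsilon_{j+1}})\qquad(1\le j\le n).\tag{17}$$
Giving both tetrahedra of layer $j$ the shape $u_j$ turns a solution of (17) into a solution of Thurston's edge equations.

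Let $P_\epsilon$ be the polytope of non-negative solutions of (16) with equal angles in the two tetrahedra of each layer. Let $\mathcal V$ be the total volume function on it. We use two theorems.

- **Guéritaud–Futer** [GF, Appendix]. The function $\mathcal V$ has a unique maximum on $P_\epsilon$. There all angles are positive, and the tetrahedra form the complete hyperbolic structure.
- **Francaviglia** [Fr]. The signed volume of any solution of the edge equations with shapes in $\mathbb C\setminus\{0,1\}$ is at most the hyperbolic volume. Equality forces the holonomy to be that of the complete structure. The ideal vertices are then the parabolic fixed points, so the shapes are the geometric ones.

Differentiating the Lobachevsky function gives $\partial\mathcal V/\partial\alpha_j=\log|E_j|$. Together with (16), this shows that the geometric shapes $u^{\rm geo}$ solve (17). It also shows that $V$ has a critical point $x^*$ with $\operatorname{Re}x_j^*=-\alpha_j/2\pi$ and $u^*=\overline{u^{\rm geo}}$.

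### 4.2. Dominance

**Proposition 4.1.** *The critical point $x^*$ of $\Xi_\epsilon$ is dominant.*

*Proof.* After complex conjugation, consider a sequence with $E_j\to1$ along which each $u_j$ converges in $\mathbb P^1$. We must show that $\lim2\sum D(u_j)<\mathrm{Vol}(K_\epsilon)$ unless $u\to u^{\rm geo}$. Call $j$ *degenerate* if $u_j$ tends to $0$, $1$ or $\infty$. Such an index contributes no volume in the limit.

Put $X_j=u_{j-1}^{\epsilon_j}$ and $Y_j=u_j^{\epsilon_j}$. Then $X_{j+1}=Y_j^{\pm1}$, and
$$X_jY_{j+1}\sim(1-Y_j)(1-X_{j+1}).\tag{18}$$
Suppose that $|Y_j|/\max(1,|X_j|)\to\infty$. Then $j\le n$, and $X_{j+1}$ tends to $0$ or $\infty$. By (18), the same supposition holds for $j+1$. This contradicts $Y_{n+1}=1$. By symmetry, $|X_j|/\max(1,|Y_j|)$ cannot tend to infinity either.

Now let $j$ be non-degenerate. Then $Y_j$ and $X_{j+1}$ are bounded, and hence so are $X_j$ and $Y_{j+1}$. By (18), neither of these tends to $0$. So a degenerate neighbour of $j$ has limit $1$. On each maximal interval $[j_0,j_1]$ of non-degenerate indices, the limit therefore solves (17) for the subword $\epsilon'=(\epsilon_{j_0},\dots,\epsilon_{j_1+1})$.

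If $\epsilon'$ is constant, this solution is real. Indeed, we may take $\epsilon'=(1,\dots,1)$ and the interval to be $[1,m]$. Define
$$t_{-1}=0,\quad t_0=1,\quad t_1^2=u_1,\quad t_{j+1}=t_1t_j-t_{j-1}.$$
Then $t_{j-1}t_{j+1}=t_j^2-1$, so $u_j=t_j^2$. The condition $u_{m+1}=1$ forces $t_{m+2}=0$. Thus $t_1$ is a zero of a Chebyshev polynomial, and is real.

If $\epsilon'$ is not constant, the interval contributes at most $\mathrm{Vol}(K_{\epsilon'})$, by Francaviglia's theorem. When no index is degenerate, the equality case of that theorem finishes the proof.

Suppose that some index is degenerate. On each interval with a non-constant subword, let $\alpha_j$ be the geometric angle for that subword. Put $\alpha_j=0$ elsewhere. Where $\alpha_j=0$, equation (16) gives
$$2\alpha_j'=\Big(\tfrac\pi2+\epsilon_j\big(\tfrac\pi2-\alpha_{j-1}\big)\Big)+\Big(\tfrac\pi2+\epsilon_{j+1}\big(\tfrac\pi2-\alpha_{j+1}\big)\Big)\in[0,2\pi].$$
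So we obtain a boundary point of $P_\epsilon$, and its volume is $\sum\mathrm{Vol}(K_{\epsilon'})$. By the theorem of Guéritaud–Futer, this is less than $\mathrm{Vol}(K_\epsilon)$. ∎

### 4.3. Proof of Theorem 1.1

Let $K=K_\epsilon$ be a knot. It remains to identify the three invariants with those of $\Xi_\epsilon$.

The edge and meridian equations have rank $2n$ [NZ]. They follow from the $2n$ independent equations (16), so the two systems are equivalent.

The state integral pairs one quantum dilogarithm for each tetrahedron with the distribution annihilated by the quantised equations [Dim, AK]. Quantisation replaces $\alpha$, $\alpha'$ and $\pi$ by $-2\pi x$, $(i\tau)^{-1}\partial_x$ and $\pi(1+1/\tau)$. For (16) the distribution is $\prod_j\delta(x_{j,1}-x_{j,2})\,\mathbf e(Q(x))$. So the state integral is $Z_{\Xi_\epsilon}$, for one of the two orientations. The word $-\epsilon$ gives the other.

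The series $\Phi_K$ of [DG] is the saddle-point expansion of the same pairing, written in a labelling of the tetrahedra for which the distribution is Gaussian. The convexity argument for (8) applies in that labelling too. Relabelling changes the pairing only by an elementary factor, by the tetrahedral symmetry of Faddeev's function [AK]. Hence $\Phi_K$ equals $\Phi_{\Xi_\epsilon}$ up to a normalising factor $c\,\tau^{m/2}\mathbf e(c'\tau+c''/\tau)$. We normalise the state integral by the same factor. Of this factor only $c\,\mathbf e(c''/\tau)$ survives in $f$. It is holomorphic and non-zero at infinity, so the proof of Theorem 1.2 is unaffected.

The rotated index is the sum of $(-q^{1/2})^{m}\prod I_\Delta(-k_i,e_i)$ over the integer combinations
$$\sum_i(e_i\alpha_i+k_i\alpha_i')=m\pi$$
of the edge and meridian equations [DGG, GHHR]. For a knot in $S^3$ these combinations form a saturated lattice [Neu; GHHR, §7]. The equations (16) are visibly a basis of that lattice, and in this basis the sum is (1). As noted in Section 3.4, it does not depend on the orientation.

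Theorem 1.1 now follows from Theorem 1.2 and Proposition 4.1. ∎

### 4.4. Examples

The word $(1,-1)$ gives the knot $4_1$, with $\Xi=(1,2,\frac12)$. By (10),
$$c_{0,0}=1-4q-5q^2+\cdots,\qquad c_{\pm1,0}=-2q-2q^2+\cdots,$$
and the other terms are $O(q^3)$. The sum $1-8q-9q^2+\cdots$ is the series in the diagonal factor of the Stokes matrix found in [FW, §4.1].

The word $(1,1,-1)$ gives the knot $5_2$, with $A=\left(\begin{smallmatrix}0&1\\1&1\end{smallmatrix}\right)$ and $\nu=(1,\frac12)$. The vectors $k=(0,0),(1,0),(0,1),(-1,-1)$ contribute $-8,2,-4,-2$ to the coefficient of $q$. This gives $I_1=-12$, in agreement with [GGM1].

## Appendix A. Faddeev's dilogarithm

Put $g(x)=\mathbf e(-\frac\tau2x^2-\frac{\tau+1}2x)$ and $x=\theta+is$.

**Lemma A.1.**

1. *On compact subsets of $-1<\theta<0$, the functions $\Phi(\tau x;\tau)$ for $\tau\to+\infty$ and $\phi(x)$ for $\tau=-N+i$ have the uniform Gevrey-1 expansion $\Psi$, after division by $\mathbf e(\tau\Lambda)$. For real $\tau\ge1$ and $\theta$ in a compact subset of $(-1,0)$, we have $\log\Phi=2\pi i\tau\Lambda+O(1+|s|)$.*
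2. *Let $\tau=-N+i$, and let $\theta$ lie in a compact subset of $(-1,\infty)$. Then $|\phi|\le e^{CN}$ for $s\ge-1$, and $|\phi/g|\le e^{CN}$ for $s\le1$. For bounded $s$, we have $|\phi|\le e^{2\pi N(H+o(1))}$ uniformly.*
3. *Let $|\tau|\ge1$, $\gamma=\cos(\frac12\arg\tau)$ and $x=(1+1/\tau)a_j+iy/\sqrt\tau$. Then $|\Phi(\tau x;\tau)|$ for $y\ge0$, and $|\Phi(\tau x;\tau)/g(x)|$ for $y\le0$, are at most $\exp(C|\tau|/\gamma^4)$.*
4. $\overline{\Phi(\bar\tau\bar x;\bar\tau)}=\Phi(\tau x;\tau)\,g(x)^{-1}\,\mathbf e\big(\frac{\tau+3+1/\tau}{12}\big).$

*Proof.* For $-1<\theta<0$ consider
$$\int_{\mathbb R+i0}\frac{e^{(x+1)t}}{(e^t-1)(1-e^{-t/\tau})}\,\frac{dt}t.\tag{19}$$
Summing residues in the upper half-plane identifies it with $\log\Phi(\tau x;\tau)$ for $\operatorname{Re}\tau>0$, and with $\log\phi(x)$ for $\tau=-N+i$. The residue at $t=0$ is
$$\tfrac\tau2x^2+\tfrac{\tau+1}2x+\tfrac{\tau+3+1/\tau}{12}.$$
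Complex conjugation moves the contour across this pole, which proves (4).

Move the contour to $\operatorname{Im}t=1$ or to $\operatorname{Im}t=-1$, according to the sign of $s$. Expand $(1-e^{-t/\tau})^{-1}$ in powers of $t/\tau$. The remainder after $J$ terms is at most $C^J|t/\tau|^{J-1}$, and integrating gives (1); compare [FW, Theorem 1.2]. The same contours give the first two bounds of (2) for $\theta$ inside the strip.

To go further to the right, iterate the second relation in equation (2) of Section 2.1 $O(N)$ times. Each step multiplies $\phi$ by $1-u$, and $\phi/g$ by $1-1/u$. This extends the two bounds. The logarithm of the product is a Riemann sum for the upper semicontinuous function $\log|1-u|$, which gives the bound by $H$.

For (3), put $\mathsf b=\sqrt\tau$. Rescaling (19) and continuing in $\tau$ gives
$$\log\Phi=\int_{\mathbb R+i0}\frac{e^{(2a_j+1)(\mathsf b+1/\mathsf b)w+2iyw}}{4\sinh(\mathsf bw)\sinh(w/\mathsf b)}\,\frac{dw}w.$$
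For $y\ge0$, use the line $\operatorname{Im}w=\gamma/|\mathsf b|$. On it, $\mathsf bw$ stays at distance at least $\gamma$ from $\pi i\mathbb Z$. Likewise $w/\mathsf b$ stays at distance at least $\min(\gamma,|w/\mathsf b|)$ from $\pi i\mathbb Z$. Since $|2a_j+1|<1$, the integrand is at most
$$C\gamma^{-2}e^{-\kappa\gamma|\mathsf b||\operatorname{Re}w|}\big(|w|^{-1}+|\mathsf b||w|^{-2}\big).$$
Its integral is $O(|\tau|/\gamma^4)$. For $y\le0$, use the reflected line and the residue at $0$. ∎
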